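\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsfonts,mathrsfs}
\usepackage[colorlinks]{hyperref}
\usepackage[neveradjust]{paralist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
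\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Purity for the lower central series]
{Purity for the lower central series of local fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$th term of the lower central series of the local fundamental group of a hypersurface complement is normally generated in codimension $k$.
The same holds for the inertia groups of Galois coverings of arbitrary regular schemes, with wild ramification allowed.
For $k=1$ this is purity of the branch locus, and for $k=2$ it contains the theorem of L\^e and Saito and the Zariski conjecture on nodal curves.
The codimension is optimal for every $k$.
As an application, we establish the L\^e--Saito theorem in positive and mixed characteristic, in the form of Abhyankar's lemma for divisors that are normal crossing only in codimension one.
\end{abstract}

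\maketitle
\tableofcontents

\section{Introduction}

The local fundamental group $\pi_x$ of a divisor $D$ in a complex manifold $S$ is the fundamental group of the complement of $D$ in a small ball around a point $x\in S$.
These groups are complicated in general: the group of every plane curve complement is a quotient of one of them.
Two classical theorems say that some of their properties are nevertheless decided in small codimension.

The first is that $\pi_x$ is generated by meridians, that is, by loops around smooth points of $D$.
Its algebraic counterpart is the Zariski--Nagata theorem on purity of the branch locus (see \cite[X, 3.1]{SGA1}).
The second goes back to Zariski's conjecture that the complement of a nodal plane curve has an abelian fundamental group.
After work of Abhyankar \cite{Abh59}, Fulton \cite{Ful80} proved this for tame coverings in any characteristic, and Deligne \cite{Del81} for the topological fundamental group.
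The local version was conjectured by Saito \cite[(2.13)]{Sai80} as part of his theory of logarithmic residues, and proved by L\^e and Saito \cite{LS84}.
Granger and Schulze \cite{GS14} supplied the last implication in the following result.

\begin{thm}[Saito, L\^e--Saito, Granger--Schulze]\label{known}
The following conditions on a reduced divisor $D$ in a complex manifold $S$ are equivalent:
\begin{enumerate}[(A)]
\item all groups $\pi_x$ are abelian;
\item $D$ is normal crossing in codimension one, that is, away from an analytic subset of codimension at least three in $S$;
\item all logarithmic $1$-forms along $D$ have weakly holomorphic residues.
\end{enumerate}
\end{thm}

Thus triviality of local fundamental groups is decided in codimension one in $S$, and commutativity in codimension two.
It is natural to ask what is decided in codimension three and higher.
One also wants to know whether this holds for a single monodromy representation, such as that of a Gau\ss--Manin connection, and whether it holds outside complex geometry.
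We show that purity and the L\^e--Saito theorem are the first two members of a sequence of theorems, one for each term of the lower central series.
The whole sequence is valid for every representation and in every characteristic.

\medskip

We write $\gamma_1(G)=G$ and $\gamma_{k+1}(G)=[\gamma_k(G),G]$, and say that a group $G$ has \emph{class at most $c$} if $\gamma_{c+1}(G)=1$.
For connected $S$ and a homomorphism $\rho\colon\pi_1(S\setminus D)\to\Gamma$, the \emph{local monodromy group} $\Gamma_x\subseteq\Gamma$ is the image of $\pi_x$.
It is defined up to conjugation.

\begin{thm}\label{top}
Let $D$ be any divisor in a connected complex manifold $S$, let $\rho\colon\pi_1(S\setminus D)\to\Gamma$ be a homomorphism to any group, and let $c\ge0$.
If $\Gamma_x$ has class at most $c$ for all $x$ outside an analytic subset of codimension at least $c+2$ in $S$, then $\Gamma_x$ has class at most $c$ for all $x\in S$.
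\end{thm}

Applied to a quotient of $\pi_x$, the theorem says that $\gamma_k(\pi_x)$ is the normal closure of the images of the groups $\gamma_k(\pi_y)$, where $y$ runs through the nearby points outside any given analytic subset of codimension greater than $k$.
The implication (B) $\Rightarrow$ (A) is the case where $c=1$ and $\rho$ is the identity of $\pi_x$.
Our proof does not use that implication.

For the algebraic version, let $X$ be a regular integral Noetherian scheme.
By a \emph{Galois covering} of $X$ we mean its normalization $Y$ in a finite Galois extension of its function field.
We denote by $I_y$ the inertia group of a point $y\in Y$, and by $\codim y$ the dimension of $\OO_{Y,y}$.
We write $y\le z$ if $z$ lies in the closure of $y$.

\begin{thm}\label{alg}
Let $Y$ be a Galois covering of $X$.
For all $z\in Y$ and $k\ge1$,
\[
\gamma_k(I_z)=\bigl\langle\gamma_k(I_y)\bigm| y\le z,\ \codim y\le k\bigr\rangle.
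\]
In particular, every irreducible component of the locus where the inertia group does not have class at most $c$ has codimension at most $c+1$.
\end{thm}

There is no assumption on the characteristic, on tameness, or on excellence.
The source of Theorem~\ref{alg} is that purity of the branch locus holds along every irreducible closed subset of $Y$, however singular it may be.
In the following statement, the Zariski--Nagata theorem is the case where $y$ is the generic point.

\begin{thm}\label{gen}
Let $y<z$ be points of a Galois covering of $X$.
Then $I_z$ is generated by the groups $I_w$ with $y<w\le z$ and $\codim w=\codim y+1$.
\end{thm}

Passing to affine cones extends the Zariski conjecture to every nilpotency class.
For instance, a Galois covering of the projective plane with abelian inertia groups is abelian, even if it is wildly ramified.

\begin{cor}\label{proj}
Let $n\ge c+1$.
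\begin{enumerate}[(1)]
\item Let $D\subset\PP^n_\CC$ be a hypersurface and $\Gamma$ a quotient of $\pi_1(\PP^n_\CC\setminus D)$.
If the groups $\Gamma_x$ have class at most $c$ outside a subvariety of codimension at least $c+2$, then $\Gamma$ has class at most $c$.
\item Consider a Galois covering of $\PP^n$ over an algebraically closed field.
If its inertia groups in codimension at most $c+1$ have class at most $c$, then so has its Galois group.
\end{enumerate}
\end{cor}

The case $k=2$ of Theorem~\ref{alg} carries the implication (B) $\Rightarrow$ (A) over to all regular local rings.
Here condition (B) means that the divisor is normal crossing at all points of codimension at most two of the ambient scheme.

\begin{thm}\label{tame}
Let $R$ be a strictly Henselian regular local ring with fraction field $K$ and residue characteristic $p\ge0$.
Let $h_1,\dots,h_r\in R$ be pairwise non-associate prime elements such that $D=V(h_1\cdots h_r)$ is normal crossing in codimension one.
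Let $L/K$ be a finite Galois extension which is unramified outside $D$ and tamely ramified at the generic points of $D$.
Then
\[
L\subseteq K\bigl(h_1^{1/m},\dots,h_r^{1/m}\bigr)
\]
for some integer $m$ invertible in $R$, and the integral closure of $R$ in $L$ is a free $R$-module.
Consequently,
\[
\pi_1^{\mathrm{tame}}(\Spec R\setminus D)\cong\prod_{\ell\ne p}\ZZ_\ell(1)^r.
\]
\end{thm}

\begin{rmk}
If $D$ is normal crossing everywhere, Theorem~\ref{tame} is Abhyankar's lemma \cite[XIII, 5.2, 5.3]{SGA1}.
For cones over nodal curves it gives Fulton's theorem.
It also shows that tameness at the generic points of $D$ forces every inertia group to have order prime to the residue characteristic.
This was known for normal crossing divisors and for nilpotent Galois groups (see \cite{KS10}).
\end{rmk}

Finally, none of the codimensions above can be lowered.

\begin{thm}\label{sharp}
For every $c\ge0$ there is a finite Galois covering of $(\CC^{c+1},0)$ whose local monodromy group has class $c+1$ at the origin and class at most $c$ at all other points.
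\end{thm}

\begin{rmk}
To our knowledge, Theorems~\ref{top} and \ref{alg} are new for every class $c\ge2$, even over $\CC$, and Theorem~\ref{tame} is new at least in mixed characteristic.
The methods have the following predecessors.
Deducing normality of inertia groups from connectedness of fibre products is the idea of Abhyankar and Fulton.
Moving a subvariety off the divisor is taken from Deligne's proof; see Nori \cite{Nor83} for far-reaching results on commutativity along these lines.
Over a field, connectedness statements like Proposition~\ref{conn} are due to Fulton--Hansen \cite{FH79} and Faltings \cite{Fal80}, and they can be used there to obtain Theorem~\ref{gen}.
They rest on reduction to the diagonal, which is not available for ramified regular local rings.
We use big Cohen--Macaulay algebras instead.
Such algebras were applied to another strengthening of purity by Zelich \cite{Zel26}.
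For connectedness of closed subsets in ramified mixed characteristic, see Scheffelin \cite{Sch26}.
\end{rmk}

\section{Local monodromy groups and inertia groups}\label{prelim}

In this section, we collect the standard facts on both kinds of groups that are needed later.

Let $U=S\setminus D$ and let $j\colon U\to S$ be the inclusion.
Fix a complex analytic Whitney stratification of $S$, with connected strata, such that $D$ is a union of strata.
Every point $x$ of a stratum $T$ has a fundamental system of \emph{standard neighborhoods} $B_x$.
Each of these is homeomorphic, compatibly with the strata, to the product of an open ball in $T$ and the open cone over a compact stratified space (see \cite[Part~I, Ch.~1]{GM88}).
Hence $B_x$ is contractible, and
\begin{equation}\label{triv}
\pi_1(B_{x'}\setminus D)\cong\pi_1(B_x\setminus D)=\pi_x
\quad\text{for $x'\in T$ with $B_{x'}\subseteq B_x$}.
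\end{equation}
In particular, the conjugacy class of $\Gamma_x$ is constant along each stratum.
Since $B_x$ is simply connected, $\pi_x$ is the normal closure of any set containing one meridian for each irreducible component of $D\cap B_x$.

All sheaves below are sheaves of sets.
They satisfy the following identity principle.

\begin{lem}\label{ident}
Let $\LL$ be a locally constant sheaf on $U$, and let $f\colon W\to S$ be a continuous map from a connected space.
Then two sections of $f^{-1}j_*\LL$ over $W$ that agree at one point are equal.
\end{lem}

\begin{proof}
The set where the sections agree is open.
Near any $w\in W$, they are induced by two sections of $\LL$ over the connected set $B_{f(w)}\setminus D$.
These coincide as soon as they have the same germ at some point of $B_{f(w)}$.
So the set where the sections agree is also closed.
\end{proof}

Now let a finite group $G$ act on a ring $B$, with ring of invariants $R$.
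The inertia group of a prime ideal $y$ of $B$ is
\[
I_y=\{g\in G\mid g(b)-b\in y\text{ for all }b\in B\}.
\]
We use the following properties.
\begin{enumerate}[({I}1)]
\item If $y\le z$, then $I_y\subseteq I_z$.
\item Let $R\to R'$ be flat and $B'=B\otimes_RR'$.
Then $(B')^G=R'$, and $I_{y'}=I_y$ for every prime $y'$ of $B'$ lying over $y$.
\item If two homomorphisms $\phi_1,\phi_2$ from $B$ to a field agree on $R$, then $\phi_2=\phi_1\circ g$ for some $g\in G$.
\end{enumerate}
The first two follow from the definitions, and the third is \cite[Ch.~V, \S2.2, Cor.\ to Thm.~2]{Bou}.

If $\Spec B$ is a Galois covering of the regular scheme $\Spec R$, then $B$ is a finite reflexive $R$-module and a catenary ring.
A prime $y$ of $B$ has the same height as its contraction to $R$, and $I_y$ is the Galois group of the induced extension of strict Henselizations.

\section{Hartogs extension for local systems}\label{hartogs}

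In this section, we prove an extension theorem for sections of $j_*\LL$ along surfaces, which may lie inside $D$.
We then deduce Theorem~\ref{top}.

Let $(Z,0)\subset(\CC^N,0)$ be a normal surface germ and let $r$ be the squared distance from the origin.
We take $Z=\{r<\eps\}$ as a representative, with $\eps$ so small that $\{r\le\eps\}$ is compact and that $r$ has no critical point on the smooth set $\{0<r\le\eps\}$.
Then
\[
Z\setminus\{0\}\cong M\times(0,\eps),
\]
where $M$ is a compact connected manifold and $r$ is the second projection.
Removing a nowhere dense analytic subset does not disconnect a connected open subset of $Z$.

\begin{lem}\label{shell}
Let $C\subset Z$ be the zero set of a non-zero holomorphic function, and let $\LL$ be a locally constant sheaf on $Z\setminus C$.
Then every section $s$ of $\LL$ over $\{r>\eps/2\}\setminus C$ extends uniquely to $Z\setminus C$.
\end{lem}

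\begin{proof}
Extensions are unique because each set $\{r>t\}\setminus C$ is connected.
So there is a smallest $t\ge0$ such that $s$ extends to $\{r>t\}\setminus C$.
Assume that $t>0$, and let $p$ be a point with $r(p)=t$.

The function $r$ is strictly plurisubharmonic and non-singular at $p$.
Taking its Levi polynomial as a coordinate $b$, we get holomorphic coordinates $(a,b)$ centered at $p$ in which
\[
r\ge t+\Re b+\kappa(|a|^2+|b|^2)
\]
for some $\kappa>0$.
An inequality of this form persists if $b$ is replaced by $b+\lambda a^2$ with $\lambda$ small.
We may therefore assume that the germ $\{b=0\}$ is not contained in $C$.

Choose a small bidisc $P=\{|a|<\alpha,\ |b|<\beta\}$ in which $C$ is the zero set of a Weierstrass polynomial in $a$, possibly of degree zero, whose roots satisfy $|a|<\alpha/2$ and are distinct for $b\ne0$.
Over the punctured disc, $b\colon P\setminus C\to\{|b|<\beta\}$ is a fibre bundle.
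It has the section $a=3\alpha/4$, which extends across $b=0$.
Hence, for each disc $\Delta=P\cap\{b=b_0\}$ with $b_0\ne0$, the map
\begin{equation}\label{zvk}
\pi_1(\Delta\setminus C)\to\pi_1(P\setminus C)
\end{equation}
is surjective.

Choose a neighborhood $W_p=M_p\times(t-\delta,t+\delta)\subseteq P$ of $p$ with $M_p\subseteq M$ open and connected.
Then choose a real $b_0>0$ so small that $\Delta$ meets $W_p$.
We have $\Delta\subseteq\{r>t\}$.
By \eqref{zvk}, the restriction of $s$ to $\Delta\setminus C$ extends to a section $s_p$ over $P\setminus C$.
The connected set $(W_p\cap\{r>t\})\setminus C$ meets $\Delta$, so $s_p=s$ on this set.

Finitely many $M_p$ cover $M$, and we may use the same $\delta$ for all of them.
Each connected component of $(W_p\cap W_q)\setminus C$ meets $\{r>t\}$, so $s_p=s_q$ on it.
Thus $s$ extends to $\{r>t-\delta\}\setminus C$, a contradiction.

It follows that $t=0$, which finishes the proof if $0\in C$.
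Otherwise $\LL$ is constant near $0$, and $s$ extends to $0$ because small punctured neighborhoods of $0$ are connected.
\end{proof}

\begin{prp}\label{ext}
Let $\LL$ be a locally constant sheaf on $U$, and let $f\colon Z\to S$ be any holomorphic map.
Then every section $s$ of $f^{-1}j_*\LL$ over $Z\setminus\{0\}$ extends to $Z$.
\end{prp}

\begin{proof}
The question is local at $0$.
We may assume that $S$ is a ball in $\CC^n$ and that $D=\{h=0\}$.
Decreasing $\eps$, we may also assume that $f$ and $s$ are defined along $\{r=\eps\}$.
For a small ball $V\subset\CC^n$ around the origin, set
\[
F\colon Z\times V\to S,\quad F(z,v)=f(z)+v,
\]
and let $j'\colon U'=F^{-1}(U)\to Z\times V$ be the inclusion.
The open embedding $(z,v)\mapsto(z,F(z,v))$ identifies $F$ with a projection.
Since $Z$ is locally connected, it follows that
\begin{equation}\label{bc}
F^{-1}j_*\LL=j'_*\LL',\quad\text{where }\LL'=F^{-1}\LL.
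\end{equation}
The restriction of this sheaf to $Z\times\{0\}$ is $f^{-1}j_*\LL$.

A section of a sheaf over a compact subset of a metrizable space extends to a neighborhood (see \cite[II, Thm.~3.3.1]{God58}).
Apply this to $s$ over $\{\eps/2\le r\le\eps\}\times\{0\}$.
After shrinking $V$, we obtain a section $\tilde s$ of $\LL'$ over $U'\cap(\{r>\eps/2\}\times V)$ which induces $s$.

For $v\in V$, the slice $U'_v\subseteq Z$ is the complement of the zero set of $h(f+v)$.
If it is non-empty, Lemma~\ref{shell} extends $\tilde s(-,v)$ to a section $\sigma_v$ over $U'_v$.
We claim that the $\sigma_v$ form a continuous section $\sigma$ of $\LL'$ over $U'$.

Let $(z_0,v_0)\in U'$, and join $z_0$ by a path in $U'_{v_0}$ to a point $z_1$ with $r(z_1)>\eps/2$.
There are a connected open neighborhood $N$ of this path and a ball $V'$ around $v_0$ such that $N\times V'\subseteq U'$.
As $V'$ is contractible, $\sigma_{v_0}|_N$ extends to a section $\tau$ over $N\times V'$.
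It agrees with $\tilde s$ on the connected set $\{z_1\}\times V'$.
Hence $\tau(-,v)=\sigma_v$ on $N$ for all $v\in V'$, which proves the claim.

By \eqref{bc}, $\sigma$ induces a section of $f^{-1}j_*\LL$ over all of $Z$.
This section agrees with $s$ on $\{r>\eps/2\}$, and therefore on $Z\setminus\{0\}$ by Lemma~\ref{ident}.
\end{proof}

We apply Proposition~\ref{ext} to a local system of subgroups.

\begin{proof}[Proof of Theorem~\ref{top}]
We argue by induction on $c$.
For $c=0$, the hypothesis says that $\rho$ kills all meridians, and the claim follows.

Let $c\ge1$, and call a point $x$ \emph{bad} if $\gamma_{c+1}(\Gamma_x)\ne1$.
The bad points form a union of strata.
Suppose that there is a bad stratum, and let $T$ be one of maximal dimension.
By hypothesis, $\codim T\ge c+2$.
Choose $x_0\in T$, and replace $S$ by $B_{x_0}$, the group $\Gamma$ by $\Gamma_{x_0}$, and the strata by the connected components of their intersections with $B_{x_0}$.
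Now $\rho$ is surjective, every stratum has $x_0$ in its closure, and no point outside $T$ is bad.

It suffices to prove the following claim.
\begin{equation}\label{claim}
\text{If $x$ lies in a stratum $\Sigma$ with $\codim\Sigma\le c$, then $\gamma_c(\Gamma_x)$ is central in $\Gamma$.}
\end{equation}
Indeed, let $\bar\Gamma$ be the quotient of $\Gamma$ by its center.
By \eqref{claim}, the local monodromy groups in $\bar\Gamma$ have class at most $c-1$ outside an analytic subset of codimension at least $c+1$.
By induction, $\bar\Gamma=\bar\Gamma_{x_0}$ has class at most $c-1$.
Then $\Gamma$ has class at most $c$, although $x_0$ is bad.

To prove \eqref{claim}, set $\Gamma(u)=\pi_1(U,u)/\ker\rho$ for $u\in U$.
Let $\LL$ be the locally constant sheaf on $U$ whose stalk at $u$ is the set of subgroups of $\Gamma(u)$.
A section of $\LL$ over a connected open set $N\ni u$ amounts to a subgroup of $\Gamma(u)$ normalized by the image of $\pi_1(N,u)$.
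For $u\in B_x\setminus D$, let $\Gamma_x(u)\subseteq\Gamma(u)$ be the image of $\pi_1(B_x\setminus D,u)$.
Then $u\mapsto\gamma_c(\Gamma_x(u))$ is a section of $\LL$ over $B_x\setminus D$, and we denote its germ by $s(x)\in(j_*\LL)_x$.
By \eqref{triv}, $s$ is a continuous section of $j_*\LL$ over $\Sigma$.

We have $\dim\Sigma\ge\dim T+2$.
Cutting $\overline\Sigma$ with general hyperplanes through $x_0$, we find an irreducible surface germ in $\overline\Sigma$ which meets $T$ only in $x_0$ and is not contained in $\overline\Sigma\setminus\Sigma$.
Let $f\colon Z\to S$ be its normalization.
Then $Z^\circ=f^{-1}(\Sigma)$ is the complement of a nowhere dense analytic subset of $Z$.

We first extend $f^{-1}s$ from $Z^\circ$ to $Z\setminus\{0\}$.
Let $z\in Z\setminus\{0\}$ and $x=f(z)$, and let $N$ be a connected open neighborhood of $z$ with $f(N)\subseteq B_x$.
Pick $z'\in N\cap Z^\circ$, set $x'=f(z')$, and choose $B_{x'}\subseteq B_x$ and $u\in B_{x'}\setminus D$.
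Since $x$ is not bad, the subgroup
\[
\gamma_c(\Gamma_{x'}(u))\subseteq\gamma_c(\Gamma_x(u))
\]
is central in $\Gamma_x(u)$.
Hence $s(x')$ is the germ of a section $t_z$ of $\LL$ over $B_x\setminus D$ whose values are central subgroups of the groups $\Gamma_x(u)$.
By Lemma~\ref{ident}, $f^{-1}t_z=f^{-1}s$ on the connected set $N\cap Z^\circ$.
As $Z^\circ$ is dense, the same lemma shows that the sections $f^{-1}t_z$ glue to a section over $Z\setminus\{0\}$.

By Proposition~\ref{ext}, this section extends to $Z$.
Its germ at $0$ lies in $(j_*\LL)_{x_0}$, so it is a normal subgroup $K$ of $\Gamma$.
By Lemma~\ref{ident}, the whole section is the pullback of the global section of $j_*\LL$ defined by $K$.
We draw two conclusions.
First, $\gamma_c(\Gamma_x)=K$ for $x\in f(Z^\circ)$, and hence for all $x\in\Sigma$.
Second, $\Gamma_{f(z)}$ centralizes $K$ for all $z\ne0$.

Every irreducible component $D_i$ of $D$ passes through $x_0$, so $f^{-1}(D_i)$ has positive dimension and contains a point $z\ne0$.
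The group $\Gamma_{f(z)}$ contains the image of a meridian of $D_i$.
Thus the centralizer of $K$ is a normal subgroup containing a meridian of every $D_i$.
It therefore equals $\Gamma$, and \eqref{claim} is proved.
\end{proof}

\begin{cor}
Consider a complex local system of rank $k\ge1$ on $S\setminus D$.
If its local monodromy groups are unipotent outside an analytic subset of codimension greater than $k$ in $S$, then they are unipotent everywhere.
\end{cor}

\begin{proof}
Unipotent subgroups of $\mathrm{GL}_k(\CC)$ have class at most $k-1$.
So every $\Gamma_x$ is nilpotent by Theorem~\ref{top}, and it is generated by unipotent images of meridians.
Its Zariski closure is then a connected nilpotent algebraic group generated by unipotent elements, and such a group is unipotent.
\end{proof}

\section{Connectedness and inertia}\label{inertia}

In this section, we establish an algebraic counterpart of Proposition~\ref{ext} and use it to prove Theorems~\ref{gen} and \ref{alg}.

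We rely on the following theorem of Hochster--Huneke \cite{HH92} in equal characteristic and Andr\'e \cite[Thm.~0.7.1]{And18} in mixed characteristic.
\emph{For every complete Noetherian local domain $(B,\mm_B)$ there is a $B$-algebra $C$ with $\mm_BC\ne C$ on which every system of parameters of $B$ is a regular sequence.}
A module with these properties over a regular local ring is flat (see \cite[6.7]{HH92}).
The surjectivity argument in the next lemma comes from Hochster's theory of solid algebras \cite{Hoc94}.

\begin{lem}\label{big}
Let $R$ be a complete regular local ring, and let $B\supseteq R$ be a domain which is finite over $R$.
Then there is a local homomorphism of local rings $B\to C$ such that $C$ is faithfully flat over $R$ and $\Spec C\to\Spec B$ is surjective.
\end{lem}

\begin{proof}
The ring $B$ is a complete local domain, and every system of parameters of $R$ is one of $B$.
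So an algebra as in the above theorem is flat over $R$.
Let $C$ be its localization at a maximal ideal containing the image of $\mm_B$.
Then $C$ is faithfully flat over $R$.

Let $E$ be the injective hull of the residue field of $R$.
The map $E\to C\otimes_RE$ is injective and therefore has an $R$-linear retraction.
Its adjoint is an $R$-linear map $\tau\colon C\to\Hom_R(E,E)=R$ with $\tau(1)=1$.
The image $J$ of the $B$-linear map
\[
C\to\Hom_R(B,R),\quad c\mapsto\bigl(b\mapsto\tau(bc)\bigr),
\]
is a non-zero finite torsion-free $B$-module.
By Nakayama's lemma, $J\otimes_Bk(\qq)\ne0$ for every prime $\qq$ of $B$.
Hence $C\otimes_Bk(\qq)\ne0$.
\end{proof}

\begin{prp}\label{conn}
Let $R$ be a complete regular local ring with algebraically closed residue field.
Let $A$ and $B$ be finite local $R$-algebras.
Assume that $A$ is a domain of dimension at least two, and that $B$ is either a domain containing $R$ or a reflexive $R$-module.
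Then the punctured spectrum of the local ring $A\otimes_RB$ is connected.
\end{prp}

\begin{proof}
The normalization of $A$ is finite and local, and its spectrum surjects onto $\Spec A$.
So we may assume that $A$ is normal.
Set $W=\Spec A\setminus\{\mm_A\}$.
Then $H^0(W,\OO_W)=A$, and the punctured spectrum of $A\otimes_RB$ is $W_B=W\times_R\Spec B$.

Suppose first that $B$ is a domain containing $R$.
Let $C$ be as in Lemma~\ref{big}, and set $W_C=W\times_R\Spec C$.
By flat base change,
\[
H^0(W_C,\OO_{W_C})=A\otimes_RC.
\]
This ring is finite over the local ring $C$.
Its fibre over the closed point consists of one point, because $A$ and $R$ have the same residue field.
So $A\otimes_RC$ is local and has no non-trivial idempotent.
Hence $W_C$ is connected, and so is its image $W_B$.

Now suppose that $B$ is reflexive.
For a prime $\qq$ of $B$ over a prime $\pp$ of $R$, we have
\[
\depth B_\qq\ge\depth_{R_\pp}B_\pp\ge\min\{2,\height\pp\}\ge\min\{2,\height\qq\}.
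\]
Thus $B$ satisfies $(S_2)$, its minimal primes contract to zero, and $\height\qq\le1$ implies $\height\pp\le1$.
By the first case, $W_B$ is the union of the connected closed sets $W_{B/\qq_i}$, where the $\qq_i$ are the minimal primes of $B$.

By Hartshorne's connectedness theorem \cite{Har62}, a local ring satisfying $(S_2)$ is connected in codimension one.
That is, any two minimal primes are joined by a chain of minimal primes in which consecutive members lie in a common prime $\qq$ of height at most one.
It remains to see that $W_{B/\qq}\ne\emptyset$ for such a $\qq$.
The ideal $\pp=\qq\cap R$ is principal since $R$ is factorial.
As $\dim A\ge2$, the scheme $W_{R/\pp}$ is non-empty.
Finally, $W_{B/\qq}\to W_{R/\pp}$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gen}]
Let $G$ be the Galois group.
We may assume that $Y=\Spec B$ and $X=\Spec R$, where $R$ is local and $z$ lies over its closed point.
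We use induction on
\[
e=\codim z-\codim y=\dim B_z/yB_z.
\]
The case $e=1$ is trivial, so let $e\ge2$.
By the induction hypothesis and (I1), it is enough to show that $I_z$ equals its subgroup
\[
H=\langle I_w\mid y\le w<z\rangle.
\]

There is a flat local homomorphism $R\to R'$ to a complete Noetherian local ring with algebraically closed residue field such that $\mm_RR'=\mm_{R'}$ (see \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA3}).
The ring $R'$ is regular, and $B'=B\otimes_RR'$ is a finite product of local rings, each reflexive over $R'$.
Every prime of $B'$ over $z$ is maximal.
Let $z'$ be one of them, and let $B''=B'_{z'}$ be the corresponding factor.
Since $z'$ has the same residue field as $R'$, its stabilizer in $G$ is $I_{z'}$.
This group equals $I_z$ by (I2).

The map $B_z\to B''$ is flat and local with zero-dimensional closed fibre.
Hence $B''/yB''$ has a quotient domain $A=B''/y'$ of dimension $e$.
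For $g\in I_z$, let
\[
Z_g\subseteq\Spec(A\otimes_{R'}B'')
\]
be the closed copy of $\Spec A$ defined by the homomorphism $a\otimes b\mapsto a\cdot g(b)$ onto $A$.

The sets $Z_g$ cover the spectrum.
Indeed, a point of it gives two homomorphisms from $B'$ to a field which agree on $R'$ and factor through $B''$.
By (I3) they differ by some $g\in G$, and this $g$ stabilizes $z'$.

A non-closed point of $Z_g\cap Z_h$ gives a prime $w'$ with $y'\le w'<z'$ such that $g(b)-h(b)\in w'$ for all $b$.
This means that $gh^{-1}\in I_{w'}$.
The image $w$ of $w'$ in $Y$ satisfies $y\le w<z$, so $gh^{-1}\in H$ by (I2).
Consequently, the closed sets
\[
\bigcup_{g\in H}Z_g\quad\text{and}\quad\bigcup_{g\in I_z\setminus H}Z_g
\]
are disjoint on the punctured spectrum.
Every $Z_g$ has non-closed points.
By Proposition~\ref{conn}, the second union is empty, and $H=I_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg}]
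Denote by $N_0$ the right-hand side of the asserted equality.
It is contained in $\gamma_k(I_z)$, and it is normal in $I_z$ because $I_z$ permutes the points $y\le z$.
We may assume that $\codim z>k$.
Define $N_{i+1}$ to be the preimage in $I_z$ of the center of $I_z/N_i$.
We show by induction on $i=0,\dots,k-1$ that
\begin{equation}\label{central}
\gamma_{k-i}(I_y)\subseteq N_i\quad\text{for all $y\le z$ with $\codim y\le k-i$}.
\end{equation}

For $i=0$, this is the definition of $N_0$.
Assume \eqref{central} for some $i\le k-2$, and let $y<z$ have codimension at most $k-i-1$.
If $y<w\le z$ and $\codim w=\codim y+1$, then (I1) gives
\[
[\gamma_{k-i-1}(I_y),I_w]\subseteq\gamma_{k-i}(I_w)\subseteq N_i.
\]
These groups $I_w$ generate $I_z$ by Theorem~\ref{gen}.
So $\gamma_{k-i-1}(I_y)$ is central modulo $N_i$, which is \eqref{central} for $i+1$.

For $i=k-1$, we find that $N_{k-1}$ contains $I_y$ for all $y\le z$ of codimension one.
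Theorem~\ref{gen}, applied to the generic point, gives $N_{k-1}=I_z$.
Thus $I_z/N_0$ has class at most $k-1$, that is, $\gamma_k(I_z)\subseteq N_0$.

For the last statement, note that $\{y\mid H\subseteq I_y\}$ is closed for each subgroup $H$ of the Galois group.
So the locus in question is closed.
The equality for $k=c+1$ bounds the codimension of its generic points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{proj}]
Pull back to the affine cone $\mathbb{A}^{n+1}$.
Away from the vertex, the local monodromy groups and the inertia groups are those of the image points in $\PP^n$.
The vertex has codimension $n+1\ge c+2$.

In case (1), the local monodromy group at the vertex is all of $\Gamma$, and Theorem~\ref{top} applies.
In case (2), the induced covering of $\mathbb{A}^{n+1}$ is the spectrum of the ring $\bigoplus_{m\ge0}H^0(Y,\OO_Y(m))$, where $Y$ is the given covering and $\OO_Y(1)$ is pulled back from $\PP^n$.
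It has a single point over the vertex, and this point is rational.
Its inertia group is therefore the whole Galois group, and Theorem~\ref{alg} applies.
\end{proof}

Theorem~\ref{gen} also extends the codimension bound of Gaffney and Lazarsfeld \cite{GL80} to all regular schemes.

\begin{cor}
Let $Y'$ be the normalization of $X$ in a finite separable extension of its function field.
For $y'\in Y'$, let $e(y')$ be the degree of the induced extension of strict Henselizations.
Then every point $z'$ with $e(z')>k$ is a specialization of a point $y'$ with $e(y')>k$ and $\codim y'\le k$.
\end{cor}

\begin{proof}
Write $Y'=Y/H$ for a Galois covering $Y$ with group $G$.
If $y\in Y$ lies over $y'$, then $e(y')$ is the size of the orbit $O_y$ of the trivial coset in $G/H$ under $I_y$.
Let $z$ lie over $z'$, and let $y<z$ satisfy $|O_y|\le k$.
Then $O_y$ is not stable under $I_z$.
By Theorem~\ref{gen}, there is a point $w$ with $y<w\le z$, $\codim w=\codim y+1$, and $|O_w|>|O_y|$.
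Starting at the generic point, we reach an orbit of size greater than $k$ in at most $k$ such steps.
\end{proof}

\section{Tame coverings}

In this section, we reduce Theorem~\ref{tame} to Abhyankar's lemma in dimension two.

\begin{proof}[Proof of Theorem~\ref{tame}]
Let $Y$ be the covering defined by $L$, with group $G$.
Since $R$ is strictly Henselian, $G$ is the inertia group of the closed point of $Y$.
Let $y\in Y$ have codimension at most two.
Over the strict Henselization at the image of $y$, the covering is tamely ramified along a normal crossing divisor.
By Abhyankar's lemma \cite[XIII, 5.2, 5.3]{SGA1}, $I_y$ is abelian and its order is invertible in the residue field of $y$.
Theorem~\ref{alg} with $k=2$ shows that $G$ is abelian.

By Theorem~\ref{gen}, $G$ is generated by the inertia groups at the divisors $V(h_i)$.
If $p>0$, a minimal prime over $(h_i,p)$ has height at most two and residue characteristic $p$.
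By (I1) and the first paragraph, the inertia group at $V(h_i)$ has order prime to $p$.
Hence $m=|G|$ is invertible in $R$.
It follows that $R$ contains a primitive $m$th root of unity and that every unit of $R$ is an $m$th power.

By Kummer theory, $L$ is generated by $m$th roots of elements of $K$.
The valuation of such an element is divisible by $m$ at each height one prime other than the $(h_i)$, because $L$ is unramified there.
As $R$ is factorial, the element is a monomial in the $h_i$ times an $m$th power.
Thus $L$ is contained in $L_m=K(h_1^{1/m},\dots,h_r^{1/m})$.
Conversely, for every $m$ invertible in $R$, the field $L_m$ has Galois group $\mu_m^r$, is unramified outside $D$, and is tame along $D$.
This gives the formula for the tame fundamental group.

The free $R$-module $R[t_1,\dots,t_r]/(t_1^m-h_1,\dots,t_r^m-h_r)$ is a Cohen--Macaulay ring which is regular in codimension one.
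So it is the integral closure of $R$ in $L_m$.
The integral closure in $L$ is its ring of invariants under a group whose order is invertible.
It is therefore a direct summand, and hence free.
\end{proof}

\begin{exa}
The implication (A) $\Rightarrow$ (B) does not carry over to tame fundamental groups in characteristic $p>0$.
The curve $y(y-x^p)=0$ is not normal crossing.
However, it is the preimage of a node under the universal homeomorphism $(x,y)\mapsto(x^p,y)$, so its local tame fundamental group is abelian.
By Theorem~\ref{alg}, what remains true is that (A) holds everywhere if it holds at the points of codimension at most two.
\end{exa}

\section{Unitriangular coverings}

In this section, we construct the coverings of Theorem~\ref{sharp} and indicate the limits of our results.

Let $U_{k+1}$ be the group of upper unitriangular matrices of size $k+1$ over $\FF_2$.
It has class exactly $k$.
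For $i=1,\dots,k$, let $\chi_i\colon U_{k+1}\to\FF_2$ be the homomorphism given by the entry in position $(i,i+1)$.
Set $R_k=\CC\{x_1,\dots,x_k\}$, with fraction field $K_k$.

\begin{lem}\label{unitri}
For each $k\ge0$ there is a Galois extension $L_k/K_k$ with group $U_{k+1}$ such that, for $i=1,\dots,k$, the fixed field of $\ker\chi_i$ is $K_k(\sqrt{h_i})$, where $h_i\in R_{i-1}[x_i]$ is a Weierstrass polynomial of positive degree.
\end{lem}

\begin{proof}
Start with $L_0=\CC$.
Given $L_{k-1}$, let $B$ be the integral closure of $R_{k-1}$ in it, and set $P=U_k$.
Then $B$ is a normal local analytic algebra.
Choose a primitive element $\xi\in\mm_B$ of $L_{k-1}/K_{k-1}$; for $k=1$, take $\xi=0$.
The fraction field $L'$ of the normal domain $B\{x_k\}$ is Galois over $K_k$ with group $P$.
The elements $x_k-g(\xi)$, $g\in P$, generate distinct prime ideals of $B\{x_k\}$, so they are independent modulo squares in $L'$.
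Therefore
\[
L''=L'\Bigl(\sqrt{x_k-g(\xi)}\Bigm| g\in P\Bigr)
\]
is Galois over $K_k$ of degree $2^{|P|}|P|$.
Its action on these square roots identifies the Galois group with the wreath product $\FF_2[P]\rtimes P$.
The augmentation of $\FF_2[P]$ defines the character of the square root of the Weierstrass polynomial
\[
h_k=\prod_{g\in P}\bigl(x_k-g(\xi)\bigr).
\]

Splitting off the last column gives $U_{k+1}=\FF_2^k\rtimes P$.
The $P$-module $\FF_2^k$ is generated by the last basis vector $e_k$.
So the map $\FF_2[P]\to\FF_2^k$, $g\mapsto ge_k$, induces a surjection $\FF_2[P]\rtimes P\to U_{k+1}$.
Under it, $\chi_k$ pulls back to the augmentation, and the other $\chi_i$ pull back to the corresponding characters of $P$.
Let $L_k\subseteq L''$ be the fixed field of its kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $k=c+1$, and consider the covering of $(\CC^k,0)$ defined by the field $L_k$ of Lemma~\ref{unitri}.
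Its group at the origin is $U_{k+1}$, of class $c+1$.
The only common zero of $h_1,\dots,h_k$ is the origin.
At any other point, some $h_i$ is a unit, so the local monodromy group lies in $\ker\chi_i$.
The same applies to the inertia groups over non-closed points of $\Spec R_k$.

Write $\ker\chi_i=1+\nn$, where $\nn$ is the algebra of strictly upper triangular matrices with vanishing entry $(i,i+1)$.
In a product of $k$ strictly upper triangular matrices of size $k+1$, only the entry $(1,k+1)$ can be non-zero.
It is the product, over $j=1,\dots,k$, of the entry $(j,j+1)$ of the $j$th factor.
Hence $\nn^k=0$, and $\gamma_k(\ker\chi_i)\subseteq1+\nn^k=\{1\}$.
So $\ker\chi_i$ has class at most $c$.
\end{proof}

\begin{exa}
Theorem~\ref{alg} fails over singular hypersurfaces.
Let $C\to\PP^1$ be a Galois covering of complex curves with a non-abelian group $G$.
Then $C\times\PP^1\to\PP^1\times\PP^1$ induces a Galois covering of the three-dimensional quadric cone.
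The inertia group over the vertex is $G$, while all other inertia groups are cyclic.
\end{exa}

\begin{rmk}
Our arguments need a bound on the class.
We do not know whether nilpotency without such a bound, or solvability, is decided in a codimension independent of the dimension of the ambient space.
The action of the symmetric group $\mathfrak{S}_5$ on its reflection representation shows that solvability is not decided in codimension three.
\end{rmk}

\end{document}
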